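# The sharp power for asymptotic stability of standing waves of the discrete Schrödinger equation in $\mathbb Z$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the discrete Schrödinger equation in $\mathbb Z$ with nonlinearity $|u|^{p-1}u$ and a generic potential $q\in\ell^{1,1}$ with one eigenvalue. Cuccagna & Tarulli proved that its small standing waves are asymptotically stable in $\ell^2$ for $p\ge7$. We prove asymptotic stability under perturbations small in $\ell^r$, $1<r\le2$, whenever $p\ge1+3r$. For $\ell^1$ perturbations this covers every $p>4$. For exponentially decaying $q$ we also prove that the statement is false when $2<p<1+3r$. In particular the power $7$ is optimal in $\ell^2$. The counterexamples come from exact travelling solitary waves of the equation without potential, which we construct for every $p>2$.

## §1 Introduction

Let $(\Delta u)(n)=u(n+1)+u(n-1)-2u(n)$ and $\langle n\rangle=\sqrt{1+n^2}$. We write $\|u\|_{\ell^{s,\sigma}}=\|\langle n\rangle^\sigma u\|_{\ell^s(\mathbb Z)}$. For a real potential $q$ we set
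$$H=-\Delta+q.\tag{1.1}$$
Our hypotheses are those of Cuccagna & Tarulli [CT].

**(H1)** $q\in\ell^{1,1}$.

**(H2)** $H$ is generic: neither $Hu=0$ nor $Hu=4u$ has a nonzero bounded solution.

**(H3)** $H$ has exactly one eigenvalue $-E_0\notin[0,4]$.

Let $\varphi_0$ be a real eigenfunction with $\|\varphi_0\|_{\ell^2}=1$. Throughout, $p>2$ and $N(u)=|u|^{p-1}u$. The equation is
$$i\partial_tu-Hu+N(u)=0.\tag{1.2}$$
It is a locally Lipschitz ODE in $\ell^2$ which conserves the norm, so its solutions belong to $C^1(\mathbb R,\ell^2)$. The substitution $u\to(-1)^ne^{-4it}\overline u$ reduces the opposite sign of $N$ to (1.2) with potential $-q$. Standing waves $e^{i\omega t}\phi_\omega$ correspond to solutions of
$$(H+\omega)\phi_\omega=N(\phi_\omega).\tag{1.3}$$
The following standard fact is proved in Appendix A.

**Lemma 1.1.** *Assume (H1)–(H3). For $\omega$ near $E_0$ there are $C^1$ maps $\omega\to\tau_\omega\in\mathbb R$ and $\omega\to h_\omega$, the latter with values in the real sequences normed by $\sup_ne^{c|n|}|h(n)|$ for some $c>0$, with the following properties. Both vanish at $E_0$, we have $\partial_\omega\tau_\omega>0$, and for $\omega>E_0$ equation (1.3) is solved by*
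$$\phi_\omega=\tau_\omega^{1/(p-1)}(\varphi_0+h_\omega).\tag{1.4}$$

Our two main results determine the powers for which these waves are asymptotically stable.

**Theorem 1.2.** *Assume (H1)–(H3). Let $1<r\le2$ and $p\ge1+3r$, or let $r=1$ and $p>4$. There is $\eta>0$ such that for every $\omega_0\in\,]E_0,E_0+\eta[$ there are $\epsilon_0,C>0$ with the following property. If $\epsilon=\|u(0)-\phi_{\omega_0}\|_{\ell^r}<\epsilon_0$, then there are $\omega_+$, $u_+\in\ell^2$ and a real $\Theta\in C^1([0,\infty[)$, with $|\omega_+-\omega_0|+\|u_+\|_{\ell^2}\le C\epsilon$, such that the solution of (1.2) satisfies*
$$\lim_{t\to+\infty}\|u(t)-e^{i\Theta(t)}\phi_{\omega_+}-e^{it\Delta}u_+\|_{\ell^2}=0.\tag{1.5}$$

**Theorem 1.3.** *Assume (H1)–(H3) and $|q(n)|\le Ce^{-c|n|}$ for some $c>0$. Let $1\le r\le2$ and $2<p<1+3r$. There is $\eta>0$ such that, for every $\omega_0\in\,]E_0,E_0+\eta[$ and every $\epsilon>0$, equation (1.2) has a solution with $\|u(0)-\phi_{\omega_0}\|_{\ell^r}<\epsilon$ for which (1.5) holds for no choice of $\omega_+,\Theta,u_+$.*

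So for exponentially decaying $q$, $p>2$ and $1<r\le2$, asymptotic stability in $\ell^r$ holds if and only if $p\ge1+3r$. This is the scaling exponent of $iu_t+iu_{xxx}+N(u)=0$, which models frequencies near an inflection point of $2-2\cos\theta$.

The case $r=2$, $p\ge7$ of Theorem 1.2 is the result of [CT]. Kevrekidis, Pelinovsky & Stefanov [KPS] obtained it independently for more rapidly decaying potentials. Mizumachi & Pelinovsky [MP] used pointwise decay estimates to reach $p>13/2$ for more localized data. To our knowledge no lower power had been reached. Later work on two eigenvalues [Ma] and on large solitons [MY] uses the septic power. For the zero solution with $q=0$ and $\ell^1$ data, the range $p>4$ is due to Mielke & Patz [MiP].

The obstacle to lowering $p$ lies in the localized terms which are linear in the radiation. The Kato smoothing used in [CT] bounds them in $L^2_t$, and this returns only the Strichartz norms of $\ell^2$ data. We first remove the conjugate linear term by a normal form; see [Ba, Ma] for normal forms in this setting. We then measure the remaining term by a Lorentz norm of its Fourier transform in time. This norm is stable under multiplication by functions of bounded variation, such as the modulated coefficients. It also controls the needed spacetime norm, through a restriction estimate of the type in [Z, So]. Restriction estimates were used for mass subcritical scattering by Masaki & Segata [MS].

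Theorem 1.3 rests on the following result.

**Theorem 1.4.** *Let $p>2$ and $q=0$. There are $\mu_j\searrow0$, $c_j\to2$, $\Omega_j\in\mathbb R$, $d_j\ge0$ and nonzero $\Phi_j\in C^1(\mathbb R,\mathbb C)$ such that $\psi_j(t,n)=e^{-i\Omega_jt}\Phi_j(n-c_jt)$ solves (1.2), as do the waves obtained by translating $\Phi_j$. For a fixed $C$,*
$$|\Phi_j(x)|\le C\big(\mu_j^3|\log\mu_j|\big)^{\frac1{p-1}}\big(e^{-\mu_j|x|}+e^{-\mu_j|x-d_j|}\big).\tag{1.6}$$
*In particular $\sup_t\|\psi_j(t)\|_{\ell^r}\to0$ if $p<1+3r$.*

Weinstein [W] found a positive $\ell^2$ threshold for ground states when $p\ge5$, and conjectured that all solutions below it tend to $0$ in $\ell^s$ for $s>2$; see also [Ki]. Stefanov & Kevrekidis [SK] proved this decay for small data and $p\ge7$. Theorem 1.4 disproves the conjecture in $\mathbb Z$ for $5\le p<7$.

The bifurcation of travelling waves from the inflection point was studied in [PR, PMC], with numerical evidence for double humped profiles. For the limiting third order equation see [YA]. Waves which persist for long finite times are constructed in [BF]. We know of no earlier proof that exact localized travelling waves exist for this lattice, even for $p=3$.

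The mechanism is the one which produces multi-bump homoclinic orbits to a reversible saddle-centre [MHO, Ch]. Rigorous results in singular limits usually compute an exponentially small splitting, as in [BGP]. We avoid this computation. If the splitting vanishes, there is a wave with one hump. If it does not, the intermediate value theorem gives waves with two humps.

We leave open the single point $(r,p)=(1,4)$, and Theorem 1.3 for slowly decaying potentials. We do not treat $p\le2$, and unlike [MP] we do not prove pointwise decay rates.

*Notation.* We set $P_d=\langle\cdot,\varphi_0\rangle\varphi_0$, $P_c=1-P_d$, $\ell^2_c=P_c\ell^2$, $R_H(\zeta)=(H-\zeta)^{-1}$ and $n^\pm=\max(\pm n,0)$. The conjugate exponent of $s$ is $s'$. We write $L^s_{t,n}=L^s(\mathbb R\times\mathbb Z)$, and $L^{s,\tau}$ is the Lorentz space. The Fourier transform in time is $\widehat g(\lambda)=\int e^{it\lambda}g(t)\,dt$.

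## §2 Linearization, modulation and set up

By the Combes–Thomas estimate, and the maximum principle near $-E_0$, for each $d>0$ there are $C,c>0$ with
$$|\varphi_0(n)|\le Ce^{-c|n|},\qquad|R_H(\zeta)P_c(n,m)|\le C\langle\zeta\rangle^{-1}e^{-c|n-m|}\quad\text{if }\operatorname{dist}(\zeta,[0,4])\ge d.\tag{2.1}$$
Let $\mathcal K$ be the space of real kernels with finite norm $\|K\|_{\mathcal K}=\sup\langle n\rangle^6\langle m\rangle^6|K(n,m)|$. It is closed under products. Kernels decaying exponentially off the diagonal act boundedly on it from both sides.

Let $N'$ be the real differential of $N$. The linearization at $\phi_\omega$ is the real linear operator
$$\mathcal L_\omega v=-i[(H+\omega)v-N'(\phi_\omega)v]=-i[(H+\omega+U_1)v+U_2\overline v],$$
where $U_1=-\frac{p+1}2\tau_\omega|\varphi_0+h_\omega|^{p-1}$ and $U_2=\frac{p-1}{p+1}U_1$. By Lemma 1.1, $U_1$ and $U_2$ are $C^1$ functions of $\omega$ with values in $\mathcal K$, and they vanish at $E_0$.

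**Lemma 2.1 (Normal form).** *For $\omega$ near $E_0$ there are $C^1$ maps $\omega\to A_\omega,B_\omega,V_\omega\in\mathcal K$, vanishing at $E_0$ and with $V_\omega=P_cV_\omega P_c$, such that $S_\omega\xi=\xi+A_\omega\xi+B_\omega\overline\xi$ satisfies*
$$\mathcal L_\omega S_\omega\xi=S_\omega\big(-i(H+\omega+V_\omega)\xi\big)\quad\text{for all }\xi\in\ell^2_c.\tag{2.2}$$

*Proof.* We look for $A=P_dAP_c$ and $B=BP_c$. Set $G=U_1(P_c+A)+U_2B$ and $V=P_cG$. Comparing the coefficients of $\xi$ and $\overline\xi$, we see that (2.2) follows from
$$A(H+E_0)=P_dG-AV,\qquad(H+2\omega)B+BH=-U_1B-U_2(P_c+A)-BV.$$
The first left hand side is inverted by multiplying on the right by $R_H(-E_0)P_c$.

For the second, note that $-2E_0-[0,4]$ does not meet $\sigma(H)$, whether $E_0>0$ or $E_0<-4$. Hence for $F=FP_c$ the equation $(H+2\omega)B+BH=F$ is solved by
$$B=\frac1{2\pi i}\oint(H+2\omega+\zeta)^{-1}F(\zeta-H)^{-1}P_c\,d\zeta,$$
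on a fixed contour close to $[0,4]$. By (2.1) both inverses are bounded on $\mathcal K$, and they are analytic in $\omega$. After applying them, the implicit function theorem at $(A,B,\omega)=(0,0,E_0)$ gives the claim. ∎

From now on $\eta$ is small, $\omega_0\in\,]E_0,E_0+\eta[$ is fixed and $\omega$ is close to $\omega_0$. Constants may depend on $\omega_0$, except in §3, §5 and §6.

**Lemma 2.2.** *For each $F\in\ell^2$ there is a unique $(\gamma_1,\omega_1,g)\in\mathbb R^2\times\ell^2_c$ with $i\gamma_1\phi_\omega+\omega_1\partial_\omega\phi_\omega+S_\omega g=F$. It satisfies*
$$|\gamma_1|+|\omega_1|+\sup_n\langle n\rangle^6|g(n)-F(n)|\le C\|F\|_{\ell^{1,-6}}.$$

*Proof.* By (1.4), $\phi_\omega=s_1(\varphi_0+O(\eta))$ and $\partial_\omega\phi_\omega=s_2(\varphi_0+O(\eta))$ in $\ell^{\infty,6}$, with $s_j=s_j(\omega)>0$. For $f=(s_2\omega_1+is_1\gamma_1)\varphi_0+g$ the equation reads $f+Kf=F$, where $K$ is real linear and has norm $O(\eta)$ from $\ell^{1,-6}$ to $\ell^{\infty,6}$. A Neumann series gives $\|f-F\|_{\ell^{\infty,6}}\le C\|F\|_{\ell^{1,-6}}$, and the claim follows. ∎

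By the inverse function theorem and gauge invariance, near the orbit of $\phi_{\omega_0}$ we have $C^1$ coordinates
$$u=e^{i\Theta}(\phi_\omega+S_\omega\xi),\qquad\xi\in\ell^2_c.\tag{2.3}$$
If $\epsilon=\|u(0)-\phi_{\omega_0}\|_{\ell^r}$ is small and $r\le2$, then $|\Theta(0)|+|\omega(0)-\omega_0|+\|\xi(0)\|_{\ell^2}\le C\epsilon$. Since $\xi=e^{-i\Theta}u-\phi_\omega-A_\omega\xi-B_\omega\overline\xi$, we also get $\|\xi(0)\|_{\ell^r}\le C\epsilon$.

For a solution of (1.2) we set $\dot\gamma=\dot\Theta-\omega$ and $w=e^{i\Theta}\xi$.

**Lemma 2.3.** *As long as $|\omega-\omega_0|+\|w\|_{\ell^2}$ is small,*
$$i\dot w=(H+V_{\omega(t)})w+F,\qquad F=P_cF,\tag{2.4}$$
$$|\dot\omega|+|\dot\gamma|\le C\|w\|^2_{\ell^{2,-3}},\qquad|F(n)|\le C\langle n\rangle^{-6}\|w\|^2_{\ell^{2,-3}}+C|w(n)|^p.\tag{2.5}$$

*Proof.* Let $v=S_\omega\xi$ and $\mathcal N=N(\phi_\omega+v)-N(\phi_\omega)-N'(\phi_\omega)v$. We have $|v(n)|\le|\xi(n)|+C\langle n\rangle^{-6}\|\xi\|_{\ell^{2,-3}}$, and $|\phi_\omega|^{p-2}$ decays exponentially. Therefore
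$$|\mathcal N(n)|\le C\big(|\phi_\omega|^{p-2}|v|^2+|v|^p\big)(n)\le C\langle n\rangle^{-6}\|\xi\|^2_{\ell^{2,-3}}+C|\xi(n)|^p.$$
In particular $\|\mathcal N\|_{\ell^{1,-6}}\le C\|\xi\|^2_{\ell^{2,-3}}$. Substituting (2.3) in (1.2) and using (2.2), we find
$$i\dot\gamma\phi_\omega+\dot\omega\partial_\omega\phi_\omega+S_\omega g=i\mathcal N-2i\dot\gamma B_\omega\overline\xi-\dot\omega(\partial_\omega S_\omega)\xi,\qquad g=\dot\xi+i(H+\dot\Theta+V_\omega)\xi.$$
Apply Lemma 2.2. The last two terms on the right are $O((|\dot\gamma|+|\dot\omega|)\|\xi\|_{\ell^2})$ in $\ell^{\infty,6}$, so they can be absorbed. This gives (2.4) and (2.5) with $F=ie^{i\Theta}g$. ∎

## §3 Spacetime estimates for $H$

We assume (H1)–(H3). The first lemma is contained in Lemmas 3.1 and 3.3 of [CT].

**Lemma 3.1.** *For $2\le s\le\infty$ and $3/\tilde s+1/s=1/2$,*
$$\|e^{-itH}P_cf\|_{L^{\tilde s}_t\ell^s}+\|e^{-itH}P_cf\|_{L^2_t\ell^{2,-2}}\le C\|f\|_{\ell^2}.$$

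The next two lemmas are proved in §5.

**Lemma 3.2.** *For $4<s\le\infty$ we have $\|e^{-itH}P_c\|_{\ell^1\to\ell^s}\le C_s\langle t\rangle^{-\frac13(1-\frac1s)}$.*

**Lemma 3.3.** *For real $\lambda$, the kernel $\mathcal R(\lambda,n,m)$ of $R_H(\lambda+i0)P_c$ is symmetric in $n,m$, and*
$$|\mathcal R(\lambda,n,m)|\le C\langle\lambda\rangle^{-1}\min(\langle n\rangle,\langle m\rangle).\tag{3.1}$$
*For $1<s<\infty$ the operators $\mathcal E_mg(t,n)=\int e^{-it\lambda}\mathcal R(\lambda,n,m)g(\lambda)\,d\lambda$ satisfy*
$$\|\mathcal E_mg\|_{L^{4s}_{t,n}}\le C_s\langle m\rangle^2\|g\|_{L^{s',2}}.\tag{3.2}$$

Fix $1<r\le2$ and set $r_*=4r/(1+3r)=(4r')'$. For functions of time let
$$\|g\|_Y=\|\widehat g\|_{L^2}+\|\widehat g\|_{L^{r',2}}.$$
The Hilbert transform is bounded on $L^{r',2}$. So multiplication by the indicator function of an interval is bounded on $Y$, uniformly in the interval. We extend functions on $[0,T]$ by zero. For $\chi\in C^1([0,T])$ we write $\chi=\chi(0)+\int_0^T\dot\chi(s)1_{[s,T]}\,ds$ and obtain
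$$\|\chi g\|_Y\le C\big(|\chi(0)|+\|\dot\chi\|_{L^1}\big)\|g\|_Y.\tag{3.3}$$
For $w$ defined on $[0,T]\times\mathbb Z$ we set
$$\|w\|_{X_T}=\|w\|_{L^\infty_t\ell^2}+\|w\|_{L^{4r}_{t,n}}+\sup_n\langle n\rangle^{-2}\|w(\cdot,n)\|_Y.$$
This norm controls $\|w\|_{L^2_t\ell^{2,-3}}$. It is finite if $w\in C([0,T],\ell^2)$, because $L^2\cap L^\infty\subset L^{r',2}$.

**Lemma 3.4.** *If $i\dot w=Hw+P_c(F+G)$ on $[0,T]$ and $w(0)=P_cf$, then, with $C$ independent of $T$,*
$$\|w\|_{X_T}\le C\Big(\|f\|_{\ell^r}+\|F\|_{L^{r_*}_{t,n}}+\sum_m\langle m\rangle^2\|G(\cdot,m)\|_Y\Big).$$

*Proof.* By density we may take $f,F,G$ finitely supported in $n$. We continue $w$ as a solution for $t>T$, with $F=G=0$ there, and set $w=0$ for $t<0$. It suffices to estimate this function on $\mathbb R$. By Lemma 3.1, $w(\cdot,n)\in L^2$. Passing to the boundary in the Laplace transform gives
$$\widehat w(\lambda,n)=-\sum_m\mathcal R(\lambda,n,m)\big(if(m)+\widehat F(\lambda,m)+\widehat G(\lambda,m)\big).\tag{3.4}$$
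We treat the three contributions separately.

*The term $f$.* The $L^\infty_t\ell^2$ bound is clear. By Lemmas 3.2 and 3.1, the sublinear map $f\to\|e^{-itH}P_cf\|_{\ell^{4r}}$ sends $\ell^1$ to $L^{s_1,\infty}_t$ and $\ell^2$ to $L^{s_2}_t$, where $3/s_j=1/j-1/(4r)$. By Marcinkiewicz interpolation it sends $\ell^r$ to $L^{4r}_t$.

The map $f\to\sum_m\mathcal R(\cdot,n,m)f(m)$ has norm at most $C\langle n\rangle^2$ from $\ell^1$ to $L^\infty$, by (3.1). It has the same bound from $\ell^2$ to $L^2$, by Lemma 3.1 and Plancherel. By real interpolation the bound holds from $\ell^r$ to $L^{r',r}\subset L^{r',2}$. This controls the $Y$ norm.

*The term $F$.* By Lemma 3.1, $e^{-itH}P_c$ maps $\ell^2$ to $L^8_{t,n}\cap L^\infty_{t,n}\subset L^{4r'}_{t,n}$. The dual statement is the $L^\infty_t\ell^2$ bound.

Next interpolate Lemma 3.2, for $s=2(r+1)/(2-r)>4$, with the $\ell^2$ bound. This gives
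$$\|e^{-itH}P_c\|_{\ell^{r_*}\to\ell^{4r}}\le C|t|^{-1/4}.$$
Since $1/r_*-1/(4r)=3/4$ and $r_*>1$, the Hardy–Littlewood–Sobolev inequality gives the $L^{4r}_{t,n}$ bound.

Finally, by the symmetry of $\mathcal R$,
$$\int g(\lambda)\sum_m\mathcal R(\lambda,n,m)\widehat F(\lambda,m)\,d\lambda=\sum_m\int F(t,m)\,\mathcal E_ng(-t,m)\,dt.$$
By (3.2) with $s=r'$, the operator $\mathcal E_n$ maps $L^{r,2}$ to $L^{4r'}_{t,n}$. By (3.2) with $s=2$ and by (3.1), it maps $L^2$ to $L^8_{t,n}\cap L^\infty_{t,n}$. Both norms are at most $C\langle n\rangle^2$. Duality gives the $Y$ bound.

*The term $G$.* The $L^\infty_t\ell^2$ bound follows from the dual of the smoothing estimate in Lemma 3.1. By (3.4) this part of $w$ equals $-(2\pi)^{-1}\sum_m\mathcal E_m\widehat G(\cdot,m)$. So the $L^{4r}_{t,n}$ bound is (3.2) with $s=r$. The $Y$ bound follows from (3.4) and (3.1). ∎

**Lemma 3.5.** *There are $\kappa_0,C>0$, independent of $T$, with the following property. Let $V\in C^1([0,T],\mathcal K)$ satisfy $\|V(0)\|_{\mathcal K}+\int_0^T\|\dot V\|_{\mathcal K}\,dt\le\kappa_0$. Then every solution $w\in C^1([0,T],\ell^2_c)$ of $i\dot w=Hw+P_c(V(t)w+F)$ obeys*
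$$\|w\|_{X_T}\le C\big(\|w(0)\|_{\ell^r}+\|F\|_{L^{r_*}_{t,n}}\big).$$

*Proof.* Applying (3.3) to each entry of $V$, we get
$$\sum_n\langle n\rangle^2\|(Vw)(\cdot,n)\|_Y\le C\kappa_0\sum_{n,m}\langle n\rangle^{-4}\langle m\rangle^{-4}\|w\|_{X_T}.$$
Use Lemma 3.4 with $G=Vw$ and absorb this finite quantity. ∎

## §4 Proof of Theorem 1.2

The case $r=1$ follows from the case of the exponent $\min(2,(p-1)/3)>1$. So let $1<r\le2$ and $p\ge1+3r$. We first prove global bounds.

**Theorem 4.1.** *Under the hypotheses of Theorem 1.2, the coordinates (2.3) exist for all $t\ge0$. On $[0,\infty[$ we have*
$$\|w\|_{L^\infty_t\ell^2}+\|w\|_{L^{4r}_{t,n}}+\|w\|_{L^2_t\ell^{2,-3}}\le C\epsilon,\qquad\|\dot\omega\|_{L^1}+\|\dot\gamma\|_{L^1}+\|F\|_{L^{r_*}_{t,n}}\le C\epsilon^2.$$

*Proof.* Let $M(T)$ be the sum of the three norms of $w$ on $[0,T]$ and of $\sup_{[0,T]}|\omega-\omega_0|$. It is continuous in $T$, and $M(0)\le C\epsilon$.

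Suppose that the coordinates exist on $[0,T]$ and that $M(T)$ is small. By (2.5), $\dot\omega$ and $\dot\gamma$ are bounded by $CM(T)^2$ in $L^1\cap L^\infty$. The condition $p\ge1+3r$ says exactly that $pr_*\ge4r$. Hence (2.5) also gives
$$\|F\|_{L^{r_*}_{t,n}}\le CM(T)^2+C\|w\|^p_{L^{pr_*}_{t,n}}\le CM(T)^2.$$
By Lemma 2.1,
$$\|V_{\omega(0)}\|_{\mathcal K}+\int_0^T\|\partial_tV_{\omega(t)}\|_{\mathcal K}\,dt\le C'\eta+CM(T)^2,$$
with $C'$ independent of $\omega_0$. For small $\eta$, Lemma 3.5 therefore applies to (2.4). It gives $M(T)\le C\epsilon+CM(T)^2$. By continuity $M(T)\le C\epsilon$ for all $T$, and the solution never leaves the domain of the coordinates. ∎

It follows that $\omega(t)\to\omega_+$, with $|\omega_+-\omega_0|\le C\epsilon$. The dual estimates used in Lemma 3.4 give
$$\|e^{it_2H}w(t_2)-e^{it_1H}w(t_1)\|_{\ell^2}\le C\|F\|_{L^{r_*}([t_1,t_2]\times\mathbb Z)}+C\|w\|_{L^2([t_1,t_2],\ell^{2,-3})}.$$
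So $e^{itH}w(t)$ converges to some $w_+\in\ell^2_c$, with $\|w_+\|_{\ell^2}\le C\epsilon$.

The operator $H$ is absolutely continuous on $\ell^2_c$, and $q$ is of trace class. By the Kato–Rosenblum theorem [RS], the limit $u_+=\lim_{t\to+\infty}e^{-it\Delta}e^{-itH}w_+$ exists. Thus $w(t)-e^{it\Delta}u_+\to0$ in $\ell^2$.

In particular $\|w(t)\|_{\ell^{2,-3}}\to0$, so $A_\omega\xi+B_\omega\overline\xi\to0$ in $\ell^2$. Now (2.3) gives (1.5). ∎

## §5 Dispersive theory for $H$

Let $\lambda(\theta)=2-2\cos\theta$ for $\operatorname{Im}\theta\ge0$. Let $f_\pm(n,\theta)$ be the Jost solutions of $Hf=\lambda(\theta)f$, asymptotic to $e^{\pm in\theta}$ as $n\to\pm\infty$. We use the following facts, valid under (H1)–(H2). See §5 of [CT] and §§3–5 of [EKT], where $\theta$ has the opposite sign.

**(J1)** The $f_\pm$ are continuous in $\theta$, and $|f_\pm(n,\theta)|\le C\langle n^\mp\rangle e^{\mp n\operatorname{Im}\theta}$.

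**(J2)** For $\pm n\ge0$ we have $f_\pm(n,\theta)=\sum_{\nu\ge0}B_\pm(n,\nu)e^{i(|n|+\nu)\theta}$, where $|B_\pm(n,\nu)|\le\beta_\nu$ for a fixed summable sequence $\beta_\nu$.

**(J3)** The Wronskian $W(\theta)=f_+(0)f_-(1)-f_+(1)f_-(0)$ has no real zeros. For $n\ge m$, the kernel of $R_H(\lambda(\theta))$ is $f_+(n,\theta)f_-(m,\theta)/W(\theta)$. For $\theta\in[0,\pi]$ this formula gives $R_H(\lambda+i0)$.

**(J4)** For real $\theta$ we have $\mathsf Tf_\mp(n,\theta)=f_\pm(n,-\theta)+\mathsf R_\pm f_\pm(n,\theta)$. The coefficients $\mathsf T=-2i\sin\theta/W$ and $\mathsf R_\pm$ have absolutely summable Fourier series. For $n\ge m$,
$$e^{-itH}P_c(n,m)=\frac1{2\pi}\int_{-\pi}^\pi e^{-it\lambda(\theta)}\,\mathsf T(\theta)f_+(n,\theta)f_-(m,\theta)\,d\theta.$$

*Proof of Lemma 3.2.* Let $n\ge m$. If $m>0$, rewrite $\mathsf Tf_-(m)$ using (J4). If $n<0$, rewrite $\mathsf Tf_+(n)$. In all cases (J2) shows that $\mathsf Tf_+(n)f_-(m)$ is a sum of at most two terms
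$$e^{i(\pm n\pm m)\theta}\sum_{\nu\in\mathbb Z}b(n,m,\nu)e^{i\nu\theta},\qquad|b(n,m,\nu)|\le\beta^*_\nu,$$
with $\beta^*$ summable and independent of $n,m$. Let $K_t=e^{it\Delta}\delta_0$ be the free kernel. By symmetry, for all $n,m$,
$$|e^{-itH}P_c(n,m)|\le C\sum_\nu\beta^*_\nu\sum_{\pm,\pm}|K_t(\pm n\pm m+\nu)|.$$
The norm from $\ell^1$ to $\ell^s$ is thus at most $C\|K_t\|_{\ell^s}$. By [MiP], $\|K_t\|_{\ell^s}\le C_s\langle t\rangle^{-(1-1/s)/3}$ for $4<s\le\infty$. ∎

The next lemma is a lattice form of the restriction theorem for a curve with an inflection point [So]. Its proof is the classical squaring argument [Z].

**Lemma 5.1.** *For $1<s<\infty$, the operator $\mathcal Eg(t,n)=\int_0^\pi e^{i(n\theta-t\lambda(\theta))}g(\theta)\,d\theta$ is bounded from $L^{s',1}$ to $L^{4s}_{t,n}$.*

*Proof.* It suffices to take $|g|\le1_E$, with $E$ contained in $[0,\pi/2]$ or in $[\pi/2,\pi]$. In $(\mathcal Eg)^2$ we change variables from $(\theta,\theta')$ to $(\theta+\theta',\lambda(\theta)+\lambda(\theta'))$. This map is injective for $\theta<\theta'$. With $x=|\theta-\pi/2|$ and $x'=|\theta'-\pi/2|$, its Jacobian is $2|\cos x-\cos x'|\ge c\,x|x-x'|$.

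Let $\nu=(2s)'\in\,]1,2[$. The Hausdorff–Young inequality on $\mathbb T\times\mathbb R$ gives
$$\|\mathcal Eg\|_{L^{4s}_{t,n}}^{2\nu}\le C\int_Ex^{1-\nu}\int_E|x-x'|^{1-\nu}\,d\theta'\,d\theta\le C|E|^{4-2\nu}.$$
Since $(4-2\nu)/(2\nu)=1/s'$, the lemma follows. ∎

*Proof of Lemma 3.3.* Let $d(\lambda)=\min(1,\operatorname{dist}(\lambda,[0,4]))$. We claim that
$$|\mathcal R(\lambda,n,m)|\le C\langle\lambda\rangle^{-1}\min(\langle n\rangle,\langle m\rangle)\,e^{-c\sqrt{d(\lambda)}\,|n-m|}.\tag{5.1}$$
Away from $[0,4]$ this follows from (2.1). Near $[0,4]$ we have, for $n\ge m$,
$$\mathcal R(\lambda,n,m)=\frac{f_+(n,\theta)f_-(m,\theta)}{W(\theta)}+\frac{\varphi_0(n)\varphi_0(m)}{E_0+\lambda}.\tag{5.2}$$
Here $|W|\ge c$, $\operatorname{Im}\theta\ge c\sqrt{d(\lambda)}$ and $\langle n^-\rangle\langle m^+\rangle\le\min(\langle n\rangle,\langle m\rangle)$. So (J1) gives (5.1), and hence (3.1).

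It suffices to prove (3.2) with $L^{s',1}$ in place of $L^{s',2}$, for every $s$. Indeed, real interpolation in $s$ then maps $L^{s',2}$ to $L^{4s,2}\subset L^{4s}$.

Suppose first that $g$ vanishes on $[0,4]$. We have $1/(4s)'=1/s'+3/(4s)$. By the Hausdorff–Young and Hölder inequalities and (5.1),
$$\|\mathcal E_mg(\cdot,n)\|_{L^{4s}_t}\le C\|\mathcal R(\cdot,n,m)\|_{L^{4s/3}(\mathbb R\setminus[0,4])}\|g\|_{L^{s'}}\le C\langle m\rangle\langle n-m\rangle^{-\frac3{2s}}\|g\|_{L^{s'}}.$$
The last factor in $n$ belongs to $\ell^{4s}$, as required.

Now let $g$ be supported in $[0,4]$. The same two inequalities bound the contribution of each $n$ with $|n|<|m|$ by $C\langle m\rangle\|g\|_{L^{s'}}$. They also bound the whole contribution of the last term of (5.2).

For $n\ge|m|$, by (J2), the first term of (5.2) contributes
$$\sum_{\nu\ge0}B_+(n,\nu)\,\mathcal Eg_m(t,n+\nu),\qquad g_m(\theta)=2\sin\theta\;g(\lambda(\theta))\,\frac{f_-(m,\theta)}{W(\theta)}.$$
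The map $g\to g_m$ has norm at most $C\langle m\rangle$ on $L^1$ and on $L^\infty$, hence on $L^{s',1}$. Lemma 5.1 and the summability of $\beta_\nu$ give the bound. The region $n\le-|m|$ is symmetric. ∎

## §6 Travelling waves: proof of Theorem 1.4

Let $\delta,\mu>0$ be small. Define $\kappa\in\,]0,\pi/2[$ by $\tan\kappa=\mu/(3\delta)$, and set
$$\theta_0=\frac\pi2-\kappa,\qquad c=2\cos\kappa\,\frac{\sinh\mu}\mu,\qquad\Omega=2-c\theta_0-2\sin\kappa\cosh\mu.$$
We look for a solution $e^{-i\Omega t}\Phi(n-ct)$ with
$$\Phi(x)=(\mu^2\sin\kappa)^{1/(p-1)}e^{i\theta_0x}f(\mu x).\tag{6.1}$$
The symbol of the linear part of the equation for $\Phi$ is $2-2\cos\theta-c\theta-\Omega$. Putting $\theta=\theta_0+\mu k$, we see that it suffices to solve
$$L(-i\partial_x)f=N(f),\qquad L(k)=\frac{2(\cosh\mu-\cos\mu k)}{\mu^2}-6\delta\,\frac{k\sinh\mu-\sin\mu k}{\mu^3}.\tag{6.2}$$

Let $Q$ be the positive even decaying solution of $Q''=Q-Q^p$. Then $Q(x)\sim c_0e^{-|x|}$ at infinity, with $c_0>0$. Set $M=2Q(0)$ and $N_*(f)=\min(|f|,M)^{p-1}f$. The function $N_*$ is globally Lipschitz, with constant $\Lambda=pM^{p-1}$. Set $\Gamma=1+8\Lambda$.

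**Lemma 6.1.** *There is a continuous function $\mu(\delta)\in\,]0,e^{-1/\delta}]$ on $]0,1[$ for which*
$$\frac1{L(k)}=\frac\alpha{1+ik}+\frac{\overline\alpha}{1-ik}-\frac\beta{k-k_0}+\int e^{-ikx}\rho(x)\,dx,$$
*where*
$$|\alpha-\tfrac12|\le\delta,\quad\tfrac\delta2\le\beta\le2\delta,\quad k_0\ge\tfrac1{2\delta},\quad\rho(-x)=\overline{\rho(x)},\quad\int e^{(p\Gamma+1)|x|}|\rho(x)|\,dx\le\delta.$$
*The quantities $\alpha,\beta,k_0$, and $\rho$ in this weighted norm, are continuous in $\delta$.*

*Proof.* Let $\delta$ range over a compact subset of $]0,1[$, and let $|\operatorname{Im}k|\le p\Gamma+3$. As $\mu\to0$, $L(k)\to(1+k^2)(1-\delta k)$ locally uniformly. For $|k|\ge1$ and $\zeta=\mu k$,
$$\mu^3L=-6\delta(\zeta-\sin\zeta)+O\big(\mu\min(1,|\zeta|^2)+\mu^2|\zeta|\big).$$
Near the real axis $|\zeta-\sin\zeta|\gtrsim\min(|\zeta|,|\zeta|^3)$. Hence $|L(k)|\gtrsim|k|$ for large $|k|$, uniformly in small $\mu$.

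By Rouché's theorem $L$ has exactly three zeros in the strip, all simple. Two of them are $\pm i$, by inspection. The third is real, since $L(\overline k)=\overline{L(k)}$, and we call it $k_0$. As $\mu\to0$,
$$k_0\to\frac1\delta,\qquad\alpha\to\frac1{2(1-i\delta)},\qquad\beta\to\frac\delta{1+\delta^2}.$$

Subtract the three polar parts from $1/L$. The remainder is holomorphic in the strip, real for real $k$, and uniformly $O(\langle k\rangle^{-1})$. It is continuous in $(\delta,\mu)$ and tends to $0$ as $\mu\to0$. By dominated convergence, the last two properties hold in $L^2$ of the lines $\operatorname{Im}k=\pm(p\Gamma+2)$. By Plancherel and Cauchy–Schwarz, they hold for $\rho$ in the stated norm.

So all the inequalities hold for $\mu$ small enough, locally uniformly in $\delta$. A continuous choice of $\mu(\delta)$ is therefore possible. ∎

From now on $\mu=\mu(\delta)$, and constants are independent of the small parameter $\delta$. For $y=(a,b,z)\in\mathbb C^3$ let $|y|=|a|+|b|+|z|$. Consider the system
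$$\begin{aligned}&a'=-a+\alpha N_*(f),\qquad b'=b-\overline\alpha N_*(f),\qquad z'=ik_0z-i\beta N_*(f),\\&f=a+b+z+\rho*N_*(f),\end{aligned}\tag{6.3}$$
for continuous $f$ with $\sup e^{-\Gamma|x|}|f(x)|<\infty$. The system is invariant under translations and under multiplication by $e^{i\vartheta}$. It is also invariant under
$$y(x)\to Jy(-x),\quad f(x)\to\overline{f(-x)},\qquad\text{where }J(a,b,z)=(\overline b,\overline a,\overline z).$$
The next lemma is a centre manifold reduction in the spirit of [IK, FS].

**Lemma 6.2.** *For every $y_0\in\mathbb C^3$, system (6.3) has a unique solution with $y(0)=y_0$. There is a function $\mathcal F(y)$, jointly continuous in $(\delta,y)$, such that every solution satisfies $f(x)=\mathcal F(y(x))$. Moreover,*
$$|\mathcal F(y)-\mathcal F(\tilde y)|\le2|y-\tilde y|,\qquad|\mathcal F(y)-a-b-z|\le C\delta|y|,\qquad|f(x+x')|\le2|y(x)|e^{\Gamma|x'|}.$$
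*If $y(x)=O(e^x)$ as $x\to-\infty$, then for all $x$*
$$\Big|\operatorname{Im}\frac{a\overline b}\alpha+\frac{|z|^2}{2\beta}\Big|\le C\delta\min(|y|^2,|y|^{2p}).\tag{6.4}$$

*Proof.* Solve the three differential equations from $x=0$ and insert the result in the last equation. This gives a fixed point problem for $f$ in the norm $\sup e^{-\Gamma|x|}|f|$. Its Lipschitz constant is at most $2\Lambda/(\Gamma-1)+\delta\Lambda\le1/2$. The term containing $y_0$ has norm at most $|y_0|$, and the map is continuous in $\delta$. Setting $\mathcal F(y_0)=f(0)$, we get all claims except (6.4) from the contraction principle and translation invariance.

Let $I$ be the expression inside the modulus in (6.4), and let $g=N_*(f)$. Since $g\overline f$ is real, (6.3) gives
$$I'=\operatorname{Im}\big(g\,\overline{(a+b+z)}\big)=-\operatorname{Im}\big(g\,\overline{\rho*g}\big).$$
Integrate from $-\infty$ to $x$ and write out the convolution. The part of the double integral in which both variables are below $x$ is real, because $\rho(-x)=\overline{\rho(x)}$. Hence
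$$|I(x)|\le\iint_{x'<x<x''}|g(x')|\,|g(x'')|\,|\rho(x'-x'')|\,dx'\,dx''.$$
We have $|g(x')|\le C\min(|y(x)|,|y(x)|^p)\,e^{p\Gamma|x'-x|}$ and $\int_0^\infty se^{p\Gamma s}|\rho(s)|\,ds\le\delta$. This proves (6.4). ∎

Thus (6.3) is equivalent to a globally Lipschitz ODE in $\mathbb C^3$. Its nonlinearity $g(y)=N_*(\mathcal F(y))$ satisfies
$$|g(y)-g(\tilde y)|\le C(|y|+|\tilde y|)^{p-1}|y-\tilde y|.\tag{6.5}$$

**Lemma 6.3.** *For a sequence $\delta\to0$, system (6.3) has a nonzero solution with $|f|<M$ and $|y(x)|\le C(e^{-|x|}+e^{-|x-d|})$ for some $d=d(\delta)\ge0$.*

*Proof. Step 1: the first hump.* Consider the equations
$$a=\alpha\int_{-\infty}^xe^{x'-x}g\,dx',\qquad b=c_0e^x-\overline\alpha\int_{-\infty}^xe^{x-x'}g\,dx',\qquad z=-i\beta\int_{-\infty}^xe^{ik_0(x-x')}g\,dx'.$$
By (6.5) they define a contraction on the ball $\sup e^{-x}|y|\le2c_0$, over a half line $]-\infty,-X_0]$ independent of $\delta$. The solution extends to $\mathbb R$ and depends continuously on $\delta$.

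Since $|e^{ik_0x}|=1$, Gronwall's inequality applies uniformly in $\delta$. On each half line $]-\infty,X]$ we get $z=O(\delta)$. We also get that $(a,b)$ converges in $C^1$, as $\delta\to0$, to the solution of the limiting equations, which is
$$(a_0,b_0)=\tfrac12(Q-Q',\,Q+Q').$$

The function $a_0^2-b_0^2=-QQ'$ has a simple zero at $0$ and is positive for $x>0$. After a small translation and rotation, both continuous in $\delta$, we may therefore assume $a(0)=\overline{b(0)}$.

Set $\tilde y(x)=Jy(-x)=(\tilde a,\tilde b,\tilde z)(x)$ and $s=\operatorname{Im}z(0)$. Then $\tilde y$ is a solution, and
$$y(0)-\tilde y(0)=(0,0,2is).\tag{6.6}$$
The integral equations give
$$|\tilde y(x)|\le Ce^{-x},\qquad|\tilde b(x)|\le Ce^{-px},\qquad|\tilde z(x)|\le C\delta e^{-px}\qquad\text{for }x\ge0.\tag{6.7}$$

*Step 2: the passage near the origin.* At any point where $|b|\le|a|$, (6.4) gives $|z|^2\le C\delta(|a|^2+|z|^2)$. At such a point $|y|\le3|a|$, and so $|g|\le6^p|a|^p$.

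Fix $X$ so large that $a_0(X)$ is small in terms of $p$. For small $\delta$ define
$$x_*=\inf\{x\ge X:|b(x)|\ge|a(x)|\}\in\,]X,\infty].$$
Between $X$ and $x_*$ we have $a'=-a+O(|a|^p)$. So $|a|$ decreases there, and $a(x)=a(X)e^{X-x}\big(1+O(|a(X)|^{p-1})\big)$. It follows that
$$\operatorname{Re}a>0,\qquad C^{-1}e^{-x}\le|a|\le|y|\le Ce^{-x}\qquad\text{for }X\le x\le x_*.\tag{6.8}$$
We also have $|f|<M$ for all $x\le x_*$: the function $f$ is close to $Q$ for $x\le X$, and small afterwards.

If $x_*=\infty$ for a sequence $\delta\to0$, the lemma is proved. We may thus assume that $x_*<\infty$ for all small $\delta$. At $x_*$,
$$(|b|^2-|a|^2)'=4|a|^2+O(|a|^{p+1})>0.$$
Hence $x_*$ is continuous in $\delta$. Moreover $x_*\to\infty$ as $\delta\to0$, since $|b_0|<|a_0|$ on $]0,\infty[$.

*Step 3: the phase at $x_*$.* On $[0,x_*]$ we have $|y|+|\tilde y|\le Ce^{-x}$. By (6.5), (6.6) and Gronwall's inequality, $|y-\tilde y|\le C|s|e^x$ on this interval. The equation for $z$ and the hypothesis $p>2$ then give
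$$|z(x)-\tilde z(x)-2ise^{ik_0x}|\le C\delta|s|\int_0^xe^{-(p-2)x'}\,dx'\le C\delta|s|.\tag{6.9}$$
At $x_*$ we have $|b|=|a|$. So (6.7) and (6.8) imply
$$C^{-1}e^{-x_*}\le Ce^{-px_*}+C|s|e^{x_*}.$$
For small $\delta$ this means $e^{-2x_*}\le C|s|$. In particular $s\ne0$, and $|\tilde z(x_*)|\le C\delta|s|$. By (6.9),
$$z(x_*)=2is\,e^{ik_0x_*}\sigma,\qquad|\sigma-1|\le C\delta.$$
Now (6.4) shows that, at $x_*$,
$$\operatorname{Im}(a\overline b/\alpha)\le-\frac{s^2}{4\delta}+C\delta s^2<0.$$

*Step 4: closing the orbit.* Consider the following nonzero quantity, evaluated at $x_*$. It is continuous in $\delta$ and invariant under rotations:
$$\Psi(\delta)=z^2\,\overline{ab}=-\frac{4s^2}{|a|^2}\,e^{2ik_0x_*}\,\sigma^2\,\overline a^{\,2}\,\alpha\,\frac{a\overline b}\alpha.$$
Each of $\sigma$, $\overline a$, $\alpha$ and $a\overline b/\alpha$ is continuous in $\delta$ and stays in a fixed open half plane whose boundary passes through $0$. A continuous argument of $\Psi$ therefore equals $2k_0x_*+O(1)$, which tends to $\infty$ as $\delta\to0$. By the intermediate value theorem, $\Psi(\delta)>0$ for a sequence $\delta\to0$.

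For such a $\delta$, rotate the solution so that $ab>0$ at $x_*$. Then $a=\overline b$ there, because $|a|=|b|$. Also $z^2>0$, so $z$ is real. Thus $y(x_*)=Jy(x_*)$. By uniqueness,
$$y(x_*+x)=Jy(x_*-x),\qquad f(x_*+x)=\overline{f(x_*-x)}.$$
The bounds already proved for $x\le x_*$ give the lemma, with $d=2x_*$. ∎

For these solutions $N_*(f)=N(f)$, and $y$ and $f$ decay exponentially. Taking the Fourier transform of (6.3) and using Lemma 6.1, we obtain (6.2). The operator in (6.2) is a nonzero multiple of $\partial_x$ plus a combination of shifts, so $f\in C^1$.

Finally, $1/\delta\le|\log\mu|$. Hence $\kappa\to0$, $c\to2$, and $\mu^2\sin\kappa\le\mu^3/(3\delta)\le\mu^3|\log\mu|$. So (6.1) satisfies (1.6). Summing (1.6) over the lattice gives
$$\sup_t\|\psi_j(t)\|_{\ell^r}\le C\mu_j^{\frac3{p-1}-\frac1r}|\log\mu_j|^{\frac1{p-1}}.$$
The same bound holds for all translates of $\Phi_j$. This proves Theorem 1.4. ∎

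## §7 Proof of Theorem 1.3

We attach a travelling wave to the standing wave by integrating backwards from $t=+\infty$, as is done for fast soliton trains in [LLT]. Write $\omega=\omega_0$, $\phi=\phi_{\omega_0}$ and $\mathcal L=\mathcal L_{\omega_0}$.

**Lemma 7.1.** *For small $\eta$ we have $\|e^{t\mathcal L}\|_{\ell^2\to\ell^2}\le C\langle t\rangle$ for all $t\in\mathbb R$.*

*Proof.* Decompose $\ell^2$ as in Lemma 2.2. We have $\mathcal L(i\phi)=0$ and $\mathcal L\partial_\omega\phi=i\phi$. On $S_\omega\ell^2_c$, by (2.2), the flow is conjugate to $e^{-it(H+\omega+V_\omega)}$. This is bounded for $t\ge0$, by Lemma 3.5 with $r=2$ and $F=0$. Negative times follow by complex conjugation. ∎

Take a wave from Theorem 1.4 with $\mu=\mu_j$ small, and drop the index $j$. For a large integer $n_0$, set
$$\psi(t,n)=e^{-i\Omega t}\Phi(n-n_0-ct),\qquad U=e^{i\omega t}\phi+\psi.$$
Below, $C$ is independent of $\mu$ and $n_0$, while $C_\mu$ is independent of $n_0$. We may assume that $\mu$ is less than half the decay rates of $q$ and $\phi$, that $c\ge1$, and that $\sup_t\|\psi(t)\|_{\ell^r}<\min(1,\epsilon/2)$.

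We have $i\partial_tU-HU+N(U)=\mathcal G$, where
$$\mathcal G=N(U)-N(e^{i\omega t}\phi)-N(\psi)-q\psi.$$
Since $|\mathcal G|\le C(|\phi|+|q|)|\psi|$, the bound (1.6) gives
$$\|\mathcal G(t)\|_{\ell^1}\le C_\mu e^{-\mu(n_0+t)}\qquad\text{for }t\ge0.\tag{7.1}$$
Let $\psi_1=e^{-i\omega t}\psi$. The function $u=U+e^{i\omega t}v$ solves (1.2) for $t\ge0$ if
$$v(t)=-i\int_t^\infty e^{(t-s)\mathcal L}\big[N(\phi+\psi_1+v)-N(\phi+\psi_1)-N'(\phi)v+e^{-i\omega s}\mathcal G\big](s)\,ds.\tag{7.2}$$

We solve (7.2) in the ball $\sup_{t\ge0}e^{\mu t}\|v(t)\|_{\ell^2}\le\mu^3$. On this ball, pointwise,
$$|N'(\phi+\psi_1+v)-N'(\phi)|\le C\big(|\phi|^{p-2}|\psi|+|\psi|^{p-1}+|v|\big).$$
The first term tends to $0$ as $n_0\to\infty$, uniformly in $n$ and $t\ge0$. So for large $n_0$ the right hand side is at most $C\mu^3|\log\mu|$, by (1.6).

By Lemma 7.1, the Lipschitz constant of (7.2) is then at most
$$C\mu^3|\log\mu|\int_0^\infty\langle s\rangle e^{-\mu s}\,ds\le C\mu|\log\mu|.$$
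We fix $\mu$ so that this is at most $1/2$. For large $n_0$, (7.1) and the contraction principle give a solution with
$$\|v(t)\|_{\ell^2}\le C_\mu e^{-\mu(n_0+t)}.\tag{7.3}$$

We next estimate $v(0)$ in $\ell^1$. The difference $u-U$ solves
$$(i\partial_t+\Delta)(u-U)=F,\qquad F=q(u-U)-N(u)+N(U)-\mathcal G.$$
Since $p>2$, we have $|N(u)-N(U)|\le C(|U|+|v|)|v|$. By Cauchy–Schwarz, (7.1) and (7.3), $\|F(t)\|_{\ell^1}\le C_\mu e^{-\mu(n_0+t)}$. We also have
$$\|e^{it\Delta}\|_{\ell^1\to\ell^1}\le C\|K_t\|_{\ell^{2,1}}\le C\langle t\rangle.$$
As $u-U\to0$ in $\ell^2$, Duhamel's formula gives $v(0)=i\int_0^\infty e^{-is\Delta}F(s)\,ds$. Therefore $\|v(0)\|_{\ell^1}\le C_\mu e^{-\mu n_0}$. For large $n_0$ we conclude that
$$\|u(0)-\phi\|_{\ell^r}\le\|\psi(0)\|_{\ell^r}+\|v(0)\|_{\ell^1}<\epsilon.$$

Choose $x_1$ with $\Phi(x_1)\ne0$, and let $t_n=(n-n_0-x_1)/c$. By (7.3),
$$|u(t_n,n)|\to|\Phi(x_1)|>0\qquad\text{as }n\to+\infty.$$
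On the other hand $\phi_{\omega_+}(n)\to0$, and $\|e^{it\Delta}u_+\|_{\ell^\infty}\to0$ for every $u_+\in\ell^2$. So (1.5) would force $u(t_n,n)\to0$. Hence (1.5) cannot hold. ∎

## Appendix A: proof of Lemma 1.1

With $\phi=\tau^{1/(p-1)}(\varphi_0+h)$ and $h=P_ch$, equation (1.3) becomes
$$h=\tau R_H(-\omega)P_cN(\varphi_0+h),\qquad\omega-E_0=\tau\langle N(\varphi_0+h),\varphi_0\rangle.$$
By (2.1), for small $c$ these equations are $C^1$ in $(\tau,h,\omega)$, with $h$ in the weighted space of the lemma. At $(0,0,E_0)$ their differential in $(\tau,h)$ is triangular and invertible. The implicit function theorem gives $\tau_\omega$ and $h_\omega$, with $\partial_\omega\tau_\omega|_{\omega=E_0}=\|\varphi_0\|_{\ell^{p+1}}^{-p-1}>0$. ∎
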